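\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\La}{\Lambda}
\newcommand{\G}{\mathcal{G}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title[Most occupied intervals]{The most occupied intervals of L\'evy processes and random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the level, or the interval of given length, at which a L\'evy process or a random walk has spent most time. Under stable-type bounds on the characteristic exponent, and without symmetry, we find the exact order of the probability that this favourite level returns near the origin. We deduce an integral test for its rate of escape, which appears to be new even for Brownian motion. We also show that it takes about $(\log t)^3$ different positions up to time $t$. For simple random walk this proves a conjecture of Erd\H{o}s and R\'ev\'esz and identifies the exponent.
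\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X=(X_t)_{t\geq0}$ be a real-valued L\'evy process with local times $L^y_t$. This paper concerns the levels $y$ that maximise
$$
\int_0^t \ind_{(y-1/2,\,y+1/2)}(X_s)\,\dd s \qquad\text{or}\qquad L^y_t .
$$
For spectrally negative $X$, Loeffen, Renaud and Zhou \cite{LRZ} expressed the Laplace transform of the occupation time of one interval, up to a first passage time, through scale functions. Li and Palmowski \cite{LP} and Noba and P\'erez \cite{NP} extended this to general weights and additive functionals. In these formulas the weight is fixed in advance. They do not show where the most occupied interval lies, or how it moves with time.

Such questions were raised for simple random walk by Erd\H{o}s and R\'ev\'esz \cite{ER84,ER87}; see also \cite{Revesz,ST}. We consider two of them. The first is how close to the origin a most visited site $V_n$ can be. Bass and Griffin \cite{BG} discovered that $|V_n|\to\infty$. They showed, for the walk and for Brownian motion, that $\liminf |V_n|\,n^{-1/2}(\log n)^{\gamma}$ is zero for $\gamma<1$ and infinite for $\gamma>11$. The critical exponent is $\gamma=1$, see Lifshits and Shi \cite{LS} and Bass \cite{Bass}. For symmetric $\alpha$-stable processes, Bass, Eisenbaum and Shi \cite{BES} proved the corresponding lower bound for $\gamma>9/(\alpha-1)$. Improvements and other symmetric L\'evy processes are treated in \cite{Marcus} and \cite[Chapter 11]{MRbook}. These works rest on Ray--Knight theorems or Gaussian isomorphisms, which need continuous paths or symmetry. To our knowledge, no integral test was known even for Brownian motion, the critical exponent was not known for any stable process with jumps, and transience itself was open for asymmetric stable processes.

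The second question is how many different sites have been most visited at some time up to $n$. Erd\H{o}s and R\'ev\'esz conjectured that this number is at most a power of $\log n$, and asked for its behaviour. We know of no earlier proof of this conjecture in dimension one. We answer both questions for a class that includes simple random walk, Brownian motion and all strictly stable processes of index greater than one.

\bigskip

We first fix the setting. The process $X$ has state space $E=\R$ or $E=\Z$. Its law when started from $z$ is $\p_z$, with $\p=\p_0$, and $\E[\ee^{\mathrm i\lambda X_t}]=\ee^{-t\Psi(\lambda)}$. When $E=\Z$ we take $X_t=\xi_{\pi_t}$, where $(\xi_k)_{k\geq0}$ is a random walk with non-zero steps and $\pi$ is an independent Poisson process of rate one. Throughout we assume that for some $\alpha,\alpha'\in(1,2]$ and $c,C>0$,
\begin{equation}\label{H}\tag{H}
\begin{gathered}
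c|\lambda|^\alpha\leq \operatorname{Re}\Psi(\lambda)\leq|\Psi(\lambda)|\leq C|\lambda|^\alpha \quad\text{for } |\lambda|\leq\pi,\\
\text{and, if } E=\R,\quad \operatorname{Re}\Psi(\lambda)\geq c|\lambda|^{\alpha'}\quad\text{for } |\lambda|>\pi .
\end{gathered}
\end{equation}
Then $X$ is recurrent and has a jointly continuous occupation density $L^y_t$ with respect to Lebesgue or counting measure, cf.\ \cite[Chapter V]{Bertoin}. The \emph{score} $\La^y_t$ of a level $y\in E$ is defined in any one of the following three ways:
\begin{itemize}
\item[(a)] $E=\R$ and $\La^y_t=\int_0^t\ind_{(y-1/2,\,y+1/2)}(X_s)\,\dd s$;
\item[(b)] $E=\R$ and $\La^y_t=L^y_t$;
\item[(c)] $E=\Z$ and $\La^y_t=\#\{0\leq k<\pi_t:\xi_k=y\}$, the number of jumps made from $y$.
\end{itemize}
The maximal score and the set of \emph{favourite levels} are
$$
\La^*_t=\max_{y\in E}\La^y_t,\qquad F_t=\{y\in E:\La^y_t=\La^*_t>0\}.
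$$
We write $I_h=[-h,h]$. The letters $c,C$ stand for positive constants that depend only on the law of $X$ and may change from line to line, and $f\asymp g$ means $cg\leq f\leq Cg$.

\subsection{Main results}

The three theorems hold for each of the scores (a), (b) and (c).

\begin{theorem}\label{T:return}
For $2\leq h\leq t^{1/\alpha}/2$,
$$
\p\left(F_u\cap I_h\neq\emptyset\text{ for some }u\geq t\right)\asymp \frac{h}{t^{1/\alpha}}\left(\log\frac{t^{1/\alpha}}{h}\right)^2 .
$$
\end{theorem}

\begin{theorem}\label{T:test}
Let $\varphi$ be positive and non-increasing. Almost surely, for every choice of $V_t\in F_t$,
$$
\liminf_{t\to\infty}\frac{|V_t|}{t^{1/\alpha}\varphi(t)}=
\begin{cases}
\infty &\text{if } \displaystyle\int^\infty \varphi(t)(\log\log t)^2\,\frac{\dd t}{t}<\infty,\\[2ex]
0 &\text{otherwise.}
\end{cases}
$$
\end{theorem}

Thus the lower limit of $|V_t|\,t^{-1/\alpha}(\log t)(\log\log t)^{\gamma}$ is zero for $\gamma\leq3$ and infinite for $\gamma>3$, whatever the index and the skewness.

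\begin{theorem}\label{T:count}
Let $\mathcal N_t$ be the number of intervals $[k,k+1)$, $k\in\Z$, that meet $\bigcup_{u\leq t}F_u$. For $t\geq2$ and $\varepsilon>0$,
$$
\E[\mathcal N_t]\asymp(\log t)^3\qquad\text{and}\qquad \p\left(\mathcal N_t\leq\varepsilon(\log t)^3\right)\leq C\varepsilon+Ct^{-1/3}.
$$
Moreover, almost surely, for all large $t$,
$$
(\log t)^3(\log\log t)^{-1-\varepsilon}\leq\mathcal N_t\leq(\log t)^3(\log\log t)^{1+\varepsilon}.
$$
\end{theorem}

Two consequences are worth stating separately. The first contains the conjecture of Erd\H{o}s and R\'ev\'esz.

\begin{corollary}\label{C:walk}
Let $(\xi_k)$ be an irreducible random walk on $\Z$ with non-zero steps of mean zero and finite variance. Let $A(n)$ be the number of sites that are most visited by $(\xi_0,\dots,\xi_k)$ for at least one $k\leq n$, ties included.
\begin{itemize}
\item[(i)] We have $\E[A(n)]\asymp(\log n)^3$ for $n\geq2$, and $\log A(n)/\log\log n\to3$ almost surely.
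\item[(ii)] The test of Theorem \ref{T:test}, with $\alpha=2$, holds for the most visited sites of $(\xi_0,\dots,\xi_n)$ as $n\to\infty$.
\end{itemize}
\end{corollary}

\begin{corollary}\label{C:stable}
Let $X$ be strictly stable of index $\alpha\in(1,2]$, with any skewness, and let $\La=L$. The number of intervals $[k\varepsilon,(k+1)\varepsilon)$ that meet $\bigcup_{u\leq1}F_u$ has mean of order $(\log(1/\varepsilon))^3$, and is almost surely $(\log(1/\varepsilon))^{3+o(1)}$, as $\varepsilon\downarrow0$. In particular this set has box dimension zero.
\end{corollary}

We do not show that $\mathcal N_t/(\log t)^3$ converges.

\begin{remark}
The exponents can be explained as follows. When the maximal score is $\ell$, the favourite unit interval has one main competitor at each of $K\asymp\log\ell$ dyadic distances. Measure each lead in units of its typical size. The smallest of the $K$ leads is then of order $1/K$, while increasing $\ell$ by a fraction $\theta$ moves each lead by about $\sqrt\theta$. So the favourite changes when $\theta\approx K^{-2}$. This gives $K^2$ favourites for each doubling of $\ell$, and $K^3$ in all. Lemmas \ref{L:upper} and \ref{L:two} prove the two halves of this picture.
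\end{remark}

The proofs use excursion theory in place of Ray--Knight theorems, and several ingredients come from elsewhere. The increment bound for truncated local times goes back to Barlow \cite{Barlow}. Cyclic shifts of bridges were applied to occupation times by Fitzsimmons and Getoor \cite{FG}. The use of translation invariance to estimate the law of a maximiser follows Molchan \cite{Molchan}, and our removal of excursions is a Poisson version of the Cameron--Martin shifts used in such persistence problems. Conditioning so that local times become independent gamma or negative binomial variables appears in \cite{MR17} and \cite{HLOZ}. The passage from a two-time estimate to exceptional times is the second moment method, as used in \cite{SS}.

\bigskip

Section \ref{S:lemmas} contains the lemmas on which everything rests. The three theorems are proved in Sections \ref{S:return}--\ref{S:count} and the corollaries in Section \ref{S:cor}. Section \ref{S:app} applies the results to spectrally negative processes.

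\section{Main lemmas}\label{S:lemmas}

Put $\beta=\alpha-1$. A distance $r$ corresponds to a time $r^\alpha$ and to a score $r^\beta$. Scores are additive functionals and commute with translations. They are continuous in $(y,t)$ in cases (a) and (b), and have unit jumps in case (c). They are also local:
\begin{equation}\label{local}
\La^y_{t'}=\La^y_t\quad\text{if } |X_u-y|>1/2\text{ for all }u\in[t,t').
\end{equation}

Let $T_y$ be the hitting time of $y$, let $\tau(s)=\inf\{t:L^0_t>s\}$, and let $(e_s)_{s>0}$ be the Poisson point process of excursions from $0$, with It\^o measure $\n$. An excursion $e$ has duration $\zeta(e)$ and radius $\rho(e)=\sup|e|$. It adds an amount $\La^y(e)$ to the score of $y$; in case (c) its initial jump is counted, so that $\La^0(e)=1$. Under $\p$,
$$
\La^y_{\tau(s)}=\sum_{v\leq s}\La^y(e_v),
$$
except that $\La^0_{\tau(s)}=s$ in case (b). We put $M_r(e)=\max_{|y|\leq r}\La^y(e)$, $L^*_t=\max_yL^y_t$ and $R(y)=\E[L^0_{T_y}]$.

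We recall some standard facts, see \cite[Chapters II, IV and V]{Bertoin}. We have $\E[\ee^{-q\tau(s)}]=\ee^{-s/u^q(0)}$, where $u^q$ is the resolvent density, and
\begin{equation}\label{fourier}
u^q(0)=\frac1{2\pi}\int\operatorname{Re}\frac{1}{q+\Psi(\lambda)}\,\dd\lambda,\qquad
R(y)=\frac1\pi\int(1-\cos\lambda y)\operatorname{Re}\frac1{\Psi(\lambda)}\,\dd\lambda .
\end{equation}
The integrals are over $\R$ if $E=\R$ and over $[-\pi,\pi]$ if $E=\Z$. For $y\neq0$, the variable $L^0_{T_y}$ is exponential with mean $R(y)=R(-y)$, and the excursions that hit $y$ have measure $1/R(y)$. Hence $s\mapsto L^y_{\tau(s)}$ is a compound Poisson process with Laplace exponent $q/(1+qR(y))$.

\subsection{Preliminary estimates}

\begin{lemma}\label{L:prelim}
\begin{itemize}
\item[(i)] For $r,t,|y|\geq1$,
$$
\p\Big(\sup_{u\leq t}|X_u|>r\Big)\leq Ctr^{-\alpha},\quad R(y)\asymp|y|^\beta,\quad \n(\rho>r/2)\asymp r^{-\beta},\quad \n(\zeta>t)\leq Ct^{-\beta/\alpha}.
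$$
\item[(ii)] For $x,z\in E$, $r,\ell\geq1$ and $\lambda>0$,
\begin{equation}\label{modulus}
\p_z\Big(\sup_{t\geq0}\,\sup_{|y-x|\leq r}\big|\La^y_t\wedge\ell-L^x_t\wedge\ell\big|\geq\lambda\Big)\leq C\exp\Big(-\frac{c\lambda^2}{\ell r^\beta}\Big).
\end{equation}
The same holds with $L^y$ in place of $\La^y$.
\item[(iii)] There is a constant $a_0$ such that for $r\geq1$ and $a\geq a_0$,
\begin{equation}\label{Mtail}
\n(M_r>a)\leq Ca^{-1}\exp(-ca/r^\beta).
\end{equation}
Consequently $\n(M_r^2;\rho>1/2)\leq Cr^\beta$.
\item[(iv)] For $t,S\geq1$ and $k\geq0$,
\begin{equation}\label{maxtail}
\p\big(\La^*_t\vee L^*_t\geq kt^{\beta/\alpha}\big)\leq C\ee^{-ck},\qquad \p\big(\La^*_{kS^{\alpha/\beta}}\leq S\big)\leq C\ee^{-ck}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}[\textbf{Proof}]
(i). The first bound follows from the maximal inequality $\p(\sup_{u\leq t}|X_u|>r)\leq Ct\sup_{|\lambda|\leq1/r}|\Psi(\lambda)|$, see \cite[Section 5.1]{BSW}. From \eqref{H} and \eqref{fourier} we get $R(y)\asymp|y|^\beta$ for $|y|\geq1$, $R(y)\leq C|y|^{\alpha'-1}$ for $|y|\leq1$, and $u^{1/t}(0)\asymp t^{\beta/\alpha}$ for $t\geq1$. The last relation gives the bound on $\n(\zeta>t)$, and also
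\begin{equation}\label{tau}
\p(\tau(s)>t)\leq Cst^{-\beta/\alpha},\qquad \E[L^0_t]\leq Ct^{\beta/\alpha},\qquad t\geq1 .
\end{equation}
Next, $\n(\rho>r)\geq1/R(\lfloor r\rfloor+1)$. For the converse take $t=\varepsilon r^\alpha$ and $s=\varepsilon t^{\beta/\alpha}$, with $\varepsilon$ a small constant and $r$ large. With probability at least $1/2$ we have both $\tau(s)\leq t$ and $\sup_{u\leq t}|X_u|\leq r$. Hence $\exp(-s\,\n(\rho>r))\geq1/2$. Bounded values of $r$ are covered by $\n(\rho>1/2)<\infty$.

(ii). Since $q/(1+qR)\geq q-q^2R$, the process $\exp(q(s-L^y_{\tau(s)})-q^2R(y)s)$ is a supermartingale for $q>0$. Apply Doob's inequality after the first visit to $y$, respectively $y'$, and optimise in $q$. For any starting point this gives
$$
\p_z\Big(\sup_t\big|L^y_t\wedge\ell-L^{y'}_t\wedge\ell\big|>\lambda\Big)\leq2\exp\Big(-\frac{\lambda^2}{4\ell R(y-y')}\Big).
$$
Dyadic chaining with the power bounds on $R$ now yields \eqref{modulus} for $L$. In case (a), $\La^y_t=L^{y'}_t$ for some $|y'-y|\leq1/2$ by the mean value theorem, and \eqref{modulus} follows. In case (c), $\La^y_t=P^y(L^y_t)$ for a unit Poisson process $P^y$. Thus $\sup_t|\La^y_t\wedge\ell-L^y_t\wedge\ell|\leq\ell\wedge\sup_{s\leq\ell}|P^y(s)-s|$, which exceeds $\lambda$ with probability at most $C\ee^{-c\lambda^2/\ell}$. A union bound over $y$ suffices, because $\log(2r+1)\leq Cr^\beta$.

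(iii). Let $a\geq a_0r^\beta$, with $a_0$ large. If an excursion before $\tau(a/2)$ has $M_r>a$, then the event in \eqref{modulus} occurs with $\ell=a$ and $\lambda=a/2$. Hence
$$
1-\exp\left(-\tfrac a2\,\n(M_r>a)\right)\leq\tfrac12\wedge C\exp(-ca/r^\beta),
$$
which gives \eqref{Mtail}. If $a_0\leq a<a_0r^\beta$, put $r'=(a/a_0)^{1/\beta}$. By \eqref{local}, $\n(M_r>a)\leq\n(M_{r'}>a)+\n(\rho>r'/2)\leq C/a$.

(iv). By (i), (ii) and \eqref{tau}, $\p(\La^*_t\geq k_0t^{\beta/\alpha})\leq1/2$ for a constant $k_0$. Subadditivity of $\La^*$ and the strong Markov property give $\p(\La^*_t\geq j(k_0t^{\beta/\alpha}+1))\leq2^{-j}$, and likewise for $L^*$. By (ii), $\p(\La^0_{\tau(bS)}\leq S)\leq1/4$ for a large constant $b$. With \eqref{tau} this gives $\p(\La^*_{k_1S^{\alpha/\beta}}\leq S)\leq1/2$ for a constant $k_1$. The second bound follows from the independence of increments.
\end{proof}

Most of the lemmas below involve a parameter $K$, the logarithm of a ratio of two distances. We call an event \emph{negligible} if its probability is at most $C\ee^{-10K}$.

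\subsection{Estimates at a single time}

\begin{lemma}\label{L:reroot}
Let $h\geq2$, $K=\log(S^{1/\beta}/h)\geq1$ and $k\geq-1$. Then
$$
\int_{S/2}^{4S}\p\left(\emptyset\neq F_{\tau(s)}\subset I_h,\ \tau(s)\geq kS^{\alpha/\beta}\right)\dd s\leq CS\left(\ee^{-K-ck}+\ee^{-10K}\right).
$$
\end{lemma}

\begin{proof}[\textbf{Proof}]
Consider the measure $\mathbb Q=\int_0^\infty\p((X_t)_{t\leq\tau(s)}\in\cdot\,)\,\dd s$ on paths of finite duration $\zeta$. It equals $\int_0^\infty p_t(0)\,\p^{\mathrm{br}}_t\,\dd t$, where $p_t$ is the density of $X_t$ and $\p^{\mathrm{br}}_t$ is the law of the bridge from $0$ to $0$ of length $t$, see \cite{FPY}. For $E=\Z$ this is immediate. A L\'evy bridge is invariant under cyclic shifts of its increments. So $\mathbb Q$ is unchanged if the path is shifted cyclically by a time $u$ chosen uniformly in $[0,\zeta]$. Such a shift translates the terminal fields $(L^y)$ and $(\La^y)$ by $-X_u$.

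Let $V$ be the smallest maximiser of the terminal score, and let
$$
\Omega_1=\{0<\La^*<5S,\ \zeta\geq1\vee kS^{\alpha/\beta}\},
$$
which is shift invariant. The events $\{\max_{I_h}\La_{\tau(4S)}\geq5S\}$ and $\{\tau(S/2)<1\}$ are negligible by \eqref{modulus} and \eqref{maxtail}. Up to $CS\ee^{-10K}$, the integral in the lemma is therefore at most
\begin{align*}
\mathbb Q\left(\Omega_1,\ |V|\leq h,\ L^0\in[S/2,4S]\right)
&=\mathbb Q\left[\frac1\zeta\int_0^\zeta\ind_{\{|V-X_u|\leq h,\ L^{X_u}\in[S/2,4S]\}}\,\dd u\,;\ \Omega_1\right]\\
&\leq4S(2h+1)\,\mathbb Q\left[\zeta^{-1};\ \Omega_1,\ L^*\geq S/2\right],
\end{align*}
where we used the occupation density formula. Let $T$ be the first time that $L^*\geq S/2$ and $T'$ the first time that $\La^*\geq5S$. Changing variables from $s$ to $t=\tau(s)$, we see that the last $\mathbb Q$-integral is at most
$$
\E\left[(T\vee1)^{-1}L^0_{T'};\ T'\geq kS^{\alpha/\beta}\right].
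$$
By \eqref{maxtail}, $\E[(T\vee1)^{-4}]\leq CS^{-4\alpha/\beta}$ and $\p(T'\geq kS^{\alpha/\beta})\leq C\ee^{-ck}$. By \eqref{modulus}, $\p(L^0_{T'}>\lambda)\leq C\ee^{-c\lambda}$ for $\lambda\geq12S$. H\"older's inequality bounds the expectation by $CS^{1-\alpha/\beta}\ee^{-ck}=CS^{-1/\beta}\ee^{-ck}$, and the lemma follows.
\end{proof}

For lower bounds it is convenient to use the maximal score as a clock. Define
$$
\vartheta(\ell)=\inf\{t:\La^*_t\geq\ell\},\qquad D(\ell,h)=\{F_{\vartheta(\ell)}\subset I_h\}.
$$
By \eqref{local}, every point of $F_{\vartheta(\ell)}$ is within $1/2$ of $X_{\vartheta(\ell)-}$. So $F_{\vartheta(\ell)}$ has diameter at most one.

\begin{lemma}\label{L:first}
There is $c_*\in(0,1)$ such that for all large $\ell$ and all $2\leq h\leq\ell^{1/\beta}$,
$$
\p\left(D(\ell,h),\ \vartheta(\ell)>c_*\ell^{\alpha/\beta}\right)\geq ch\ell^{-1/\beta}.
$$
\end{lemma}

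\begin{proof}[\textbf{Proof}]
By Lemma \ref{L:prelim} there is a constant $b$ such that, with probability at least $3/4$, we have $\vartheta(\ell)\leq b\ell^{\alpha/\beta}$ and $F_{\vartheta(\ell)}\subset I_{b\ell^{1/\beta}}$. Consider the event that some level gains a score $\ell$ during a time interval of length $c_*\ell^{\alpha/\beta}$ starting before $b\ell^{\alpha/\beta}$. By \eqref{maxtail} and a union bound, it has probability at most $Cc_*^{-1}\exp(-cc_*^{-\beta/\alpha})$. We choose $c_*$ so that this is less than $1/4$.

Suppose that the first event occurs and the second does not. Then $F_{\vartheta(\ell)}$ lies in one of at most $C\ell^{1/\beta}/h$ fixed intervals $J=[jh/4,(j+1)h/4+1]$. Restart the process when it first comes within distance $1/2$ of $J$, and take its position then as the new origin. The new scores agree with the old ones on $J$ and are no larger elsewhere. Also $J$ lies within distance $h/4+3/2\leq h$ of the new origin. So the restarted process satisfies the event in the lemma. The strong Markov property and a sum over $J$ complete the proof.
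\end{proof}

\subsection{Stability of the favourite level}

\begin{lemma}\label{L:upper}
Let $h\geq2$, $K=\log(S^{1/\beta}/h)\geq1$ and $k\geq0$. Then
$$
\p\left(F_t\cap I_h\neq\emptyset\text{ and }\La^*_t\in[S,2S]\text{ for some }t\geq kS^{\alpha/\beta}\right)\leq CK^2\ee^{-K-ck}+C\ee^{-9K}.
$$
\end{lemma}

\begin{proof}[\textbf{Proof}]
We choose, in this order, a small constant $\kappa$, a large constant $H$ and a small constant $\delta$. Until $\delta$ is fixed at the end of Step 1, the constants $c,C$ do not depend on it. We may assume that $K$ is large in terms of all these. Put
$$
w=\frac{\delta S}{K^2},\qquad r_0=w^{1/\beta},\qquad a(y)=\sqrt{w|y|^\beta},\qquad \eta=a(h).
$$
Note that $w/\eta=\eta/h^\beta=\sqrt\delta\,K^{-1}\ee^{\beta K/2}$ exceeds any fixed power of $K$.

In Steps 1 and 2 we fix $s_1\in[S/2,4S]$. Let $\Pi$ be the Poisson random measure formed by the excursions $e_s$, $s\leq s_1$, with their indices forgotten. It determines $\tau(s_1)$ and the scores $\La^y:=\La^y_{\tau(s_1)}$. Define
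$$
m=\max_{I_h}\La^y,\qquad Z=\sup_{h<|y|\leq r_0}\frac{\La^y-m}{a(y)},
$$
$$
\mathcal B=\left\{\La^y\leq m-w/2\text{ for all }|y|>r_0,\ \ \tau(s_1)\geq kS^{\alpha/\beta}\right\},
$$
$$
p(s_1)=\p\left(\emptyset\neq F_{\tau(s_1)}\subset I_{Hh},\ \tau(s_1)\geq(k-1)S^{\alpha/\beta}\right).
$$

\step{Step 1.} We show, by removing a few excursions, that
\begin{equation}\label{static}
\p(\mathcal B,\ Z\leq u)\leq\ee^{u/8}p(s_1)+\ee^{-10K},\qquad 1\leq u\leq41K .
\end{equation}
For an integer $x$ with $|x|\geq Hh$, let $\mathcal E_x$ be the set of excursions that hit $x$ and satisfy
$$
\min_{|y-x|\leq\kappa|x|}\La^y(e)\geq\frac{R(x)}2,\qquad \rho(e)\leq\frac{|x|}\kappa,\qquad \zeta(e)\leq\Big(\frac{|x|}\kappa\Big)^{\alpha},\qquad M_h(e)\leq h^\beta\Big(\frac{|x|}h\Big)^{\beta/4}.
$$
After hitting $x$, an excursion evolves as $X$ under $\p_x$ up to $T_0$. It gains local time at least $R(x)$ at $x$ with probability $\ee^{-1}$. By \eqref{modulus}, the first condition therefore has conditional probability at least $\ee^{-1}-C\exp(-c\kappa^{-\beta})\geq1/4$. By Lemma \ref{L:prelim}(i) and \eqref{Mtail}, the excursions violating one of the other conditions have measure at most
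$$
C\kappa^\beta|x|^{-\beta}+Ch^{-\beta}\exp\left(-c(|x|/h)^{\beta/4}\right).
$$
This is less than $1/(8R(x))$ for $\kappa$ small and $H$ large. Hence $\n(\mathcal E_x)\asymp|x|^{-\beta}$.

Choose integers $x_i$ with $Hh\leq|x_i|\leq r_0$, at most $C/\kappa$ in each dyadic range, so that the intervals $\{|y-x_i|\leq\kappa|x_i|\}$ cover $\{Hh\leq|y|\leq r_0\}$. There are at most $CK$ of them. Because of the condition on $\rho$, an excursion belongs to at most a constant number $Q$ of the sets $\mathcal E_{x_i}$. Give each excursion an independent uniform label in $\{1,\dots,Q\}$. Say that it has \emph{type} $i$ if it lies in $\mathcal E_{x_i}$ and its label is the rank of $\mathcal E_{x_i}$ among the sets containing it. The numbers $N_i$ of excursions of type $i$ in $\Pi$ are independent Poisson variables, with means
$$
\lambda_i\asymp S|x_i|^{-\beta}\geq K^2/\delta .
$$

Let $k_i=\lceil C_1u\sqrt{w/|x_i|^\beta}\,\rceil$, where $C_1\geq1$ is a constant depending only on the lower bound for $R$. As $w\geq|x_i|^\beta$, rounding up at most doubles this number. Suppose that $k_i$ excursions of type $i$ are removed from $\Pi$, for every $i$. This has three effects.
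\begin{itemize}
\item For $Hh\leq|y|\leq r_0$, the score of $y$ drops by at least $3ua(y)$, if $C_1$ is large enough.
\item Each score in $I_h$ drops by at most $2C_1u\eta\sum_i(|x_i|/h)^{-\beta/4}\leq u\eta$, if $H$ is large enough.
\item The duration $\tau(s_1)$ drops by at most $Cur_0^\alpha\leq S^{\alpha/\beta}$.
\end{itemize}
Since $u\eta<w/2$, the removal turns a configuration in $\mathcal B\cap\{Z\leq u\}$ into a configuration in the event that defines $p(s_1)$.

Given the vector of counts $N=(N_i)$, the excursions of each type are independent and identically distributed. So removing $k_i$ of type $i$ at random changes the law of $\Pi$ given $N=(n_i)$ into its law given $N=(n_i-k_i)$. It remains to compare the probabilities of these two count vectors. We have $k_i\leq\varepsilon\sqrt{\lambda_i}$, where $\varepsilon=Cu\sqrt\delta/K\leq1$. Since $\E[\exp(|N_i-\lambda_i|/\sqrt{\lambda_i})]\leq C$, there is a constant $C_2$ such that $N$ takes values in the set
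$$
\Big\{n:\ \sum_i|n_i-\lambda_i|/\sqrt{\lambda_i}\leq C_2K\Big\}
$$
with probability at least $1-\ee^{-10K}$. For $n$ in this set and $\delta$ small, $|n_i-\lambda_i|+k_i\leq(C_2K+1)\sqrt{\lambda_i}\leq\lambda_i/2$. Therefore
$$
\frac{\p(N=(n_i))}{\p(N=(n_i-k_i))}\leq\prod_i\Big(\frac{\lambda_i}{n_i-k_i}\Big)^{k_i}\leq\exp\Big(2\sum_ik_i\,\frac{|n_i-\lambda_i|+k_i}{\lambda_i}\Big)\leq\ee^{C\varepsilon K}\leq\ee^{Cu\sqrt\delta}.
$$
We fix $\delta$ so that the last constant satisfies $C\sqrt\delta\leq1/8$. Summing over $n$ gives \eqref{static}.

\step{Step 2.} Let
$$
A_s(k)=\Big\{\La^*_{\tau(s)}\leq\max_{I_h}\La_{\tau(s)}+\eta,\ \ \tau(s)\geq kS^{\alpha/\beta}\Big\}.
$$
We show that
\begin{equation}\label{window}
\p\left(A_s(k)\text{ occurs for some }s\in[s_1-2w,s_1-w]\right)\leq Cp(s_1)+C\ee^{-10K}.
\end{equation}
Let $\sigma$ be the first $s\geq s_1-2w$ at which $A_s(k)$ occurs. This is a stopping time of the excursion process, and the infimum is attained by right-continuity.

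Call an excursion \emph{tame} if $\La^y(e)\leq a(y)$ for $h<|y|\leq r_0$ and $\La^y(e)=0$ for $|y|>r_0$. Let $\mathcal R$ be the set of numbers $2^{-j}r_0$, $j\geq0$, that exceed $h$. By \eqref{Mtail}, the excursions that are not tame have measure at most
$$
\n(\rho>r_0/2)+\sum_{r\in\mathcal R}\n(M_r>a(r/2))\leq\frac Cw\Big(1+\sum_{j\geq0}2^{j\beta/2}\exp(-c2^{j\beta/2})\Big)\leq\frac Cw .
$$
Let $\mathcal T$ be the event that $\sigma\leq s_1-w$, that all excursions with index in $(\sigma,\sigma+2w]$ are tame, and that
$$
\big|\La^y_{\tau(\sigma+v)}-\La^y_{\tau(\sigma)}-v\big|\leq B\eta\qquad\text{for all } y\in I_h,\ v\leq2w .
$$
Given the past at $\sigma$, tameness has probability at least $c$. By \eqref{modulus}, the last condition fails with probability at most $C\ee^{-cB^2}$. For a large constant $B$ we get
\begin{equation}\label{future}
\p(\sigma\leq s_1-w)\leq C\,\p(\mathcal T).
\end{equation}

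Let $U^y(v)$ be the sum of $\La^y(e_s)$ over the tame excursions with $s\in(s_1-v,s_1]$. On $\mathcal T$, with $v=s_1-\sigma\in[w,2w]$,
\begin{equation}\label{gap}
\La^y-m\leq U^y(v)-v+(B+1)\eta,\qquad |y|>h .
\end{equation}
As $U^y=0$ for $|y|>r_0$, this shows that $\mathcal T\subset\mathcal B$.

Next let $\Omega_2$ be the $\Pi$-measurable event that $m\leq s_1+K\sqrt{Sh^\beta}$ and
$$
\sum_{e\in\Pi:\ \rho(e)>1/2}\Big(\frac{M_r(e)^2}{wr^\beta}\wedge1\Big)\leq C_3\,\frac Sw\qquad\text{for all }r\in\mathcal R .
$$
By Lemma \ref{L:prelim}(iii), the exponential of each of these sums has mean at most $\ee^{CS/w}$. Since $S/w\geq K^2$, this and \eqref{modulus} show that the complement of $\Omega_2$ is negligible for a large constant $C_3$. We claim that
\begin{equation}\label{backward}
\p(\mathcal T\mid\Pi)\leq C\ee^{-u/4}\qquad\text{on }\Omega_2\cap\{Z>u\}.
\end{equation}

The point is that only one competitor needs to be followed. We may assume $u\geq4(B+5)$. On $\{Z>u\}$ choose, as a measurable function of $\Pi$, a level $y$ with $h<|y|\leq r_0$ and $z:=(\La^y-m)/a(y)>u$. Let $b_j$ be the finitely many non-zero contributions of tame excursions to $\La^y$. Given $\Pi$, their indices are of the form $s_1-v_j$, with the $v_j$ independent and uniform on $[0,s_1]$. We have $b_j\leq a(y)$, and on $\Omega_2$,
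$$
\sum_jb_j^2\leq CS|y|^\beta,\qquad \frac v{s_1}\sum_jb_j-v\leq\frac{4w}S\left(K\sqrt{Sh^\beta}+za(y)\right)\leq\Big(4+\frac z4\Big)a(y)\quad\text{for } v\leq2w .
$$
So by \eqref{gap}, the event $\mathcal T$ implies that $\sum_jb_j(\ind_{\{v_j\leq v\}}-v/s_1)\geq za(y)/2$ for some $v\leq2w$. This sum, divided by $1-v/s_1$, is a martingale in $v$ given $\Pi$. Apply Doob's inequality to its exponential with parameter $(1-2w/s_1)/a(y)\geq1/(2a(y))$. The conditional probability is then at most
$$
\ee^{-z/4}\prod_j\E\Big[\exp\Big(\frac{b_j}{a(y)}\Big(\ind_{\{v_j\leq2w\}}-\frac{2w}{s_1}\Big)\Big)\,\Big|\,\Pi\Big]\leq\exp\Big(-\frac z4+\frac{2w}{s_1}\sum_j\frac{b_j^2}{a(y)^2}\Big)\leq C\ee^{-u/4}.
$$
This proves \eqref{backward}. Splitting according to the value of $Z$ and using \eqref{static},
$$
\p(\mathcal T)\leq C\sum_{u=1}^{\lceil40K\rceil}\ee^{-u/4}\,\p(\mathcal B,\ Z\leq u)+C\ee^{-10K}\leq Cp(s_1)+C\ee^{-10K}.
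$$
Together with \eqref{future} this gives \eqref{window}.

\step{Step 3.} If $A_s(k)$ occurs for some $s\in[S/2,3S]$, then the event in \eqref{window} occurs for all $s_1\in[s+w,s+2w]$. Integrating over $s_1$ and applying Lemma \ref{L:reroot} with $Hh$ in place of $h$, we obtain
\begin{equation}\label{block}
\begin{split}
\p\left(A_s(k)\text{ occurs for some }s\in[S/2,3S]\right)&\leq\frac Cw\int_{S/2}^{4S}\left(p(s_1)+\ee^{-10K}\right)\dd s_1\\
&\leq CK^2\ee^{-K-ck}+C\ee^{-9K}.
\end{split}
\end{equation}

Now suppose that the event in the lemma occurs at time $t$, and put $s=L^0_t$. By \eqref{modulus} and \eqref{Mtail}, outside a negligible event we have $s\in[3S/4,9S/4]$, and $M_h(e_v)\leq\eta/2$ for all $v\leq3S$. For $s'$ slightly smaller than $s$ it follows that
$$
\La^*_{\tau(s')}\leq\La^*_t=\max_{I_h}\La_t\leq\max_{I_h}\La_{\tau(s)}\leq\max_{I_h}\La_{\tau(s')}+\eta .
$$
So there is a first $\sigma_0\in[S/2,3S]$ at which $A_{\sigma_0}(0)$ occurs. If $\tau(\sigma_0)\geq kS^{\alpha/\beta}/2$, we apply \eqref{block} with $k/2$. Otherwise the process restarted at $\tau(\sigma_0)$ has maximal score at most $2S$ after a time $kS^{\alpha/\beta}/2$. By the strong Markov property and \eqref{maxtail}, this case has probability at most $C\ee^{-ck}$ times the bound \eqref{block} with $k=0$.
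\end{proof}

\subsection{Instability of the favourite level}

The next lemma shows that the window length $S/K^2$ used above cannot be increased.

\begin{lemma}\label{L:two}
Let $z\in E$, $2\leq h\leq h'$ and $\ell\leq\ell'$, with $K=\log(\ell^{1/\beta}/h')\geq1$. Put $\theta=\min\{1,(\ell'-\ell)/\ell\}$, $D=D(\ell,h)$ and $D'=D(\ell',h')$. Then
$$
\p_z(D\cap D')\leq C\ee^{-cK\sqrt\theta}\left(\p_z(D)+\p_z(D')\right)+C\ee^{-10K}.
$$
\end{lemma}

\begin{proof}[\textbf{Proof}]
We may assume that $K$ is large and that $\theta\geq K^{-2}$. Let $T$ be the first time that $\max_{I_h}\La\geq\ell$, and $T'$ the first time that $\max_{I_{h'}}\La\geq\ell'$. Then
$$
D=\{\La^y_T<\ell\text{ for all }y\notin I_h\},\qquad D'=\{\La^y_{T'}<\ell'\text{ for all }y\notin I_{h'}\}.
$$
Consider the points $y_j=4^j$ that lie in $[h'\ee^{K/3},h'\ee^{2K/3}]$. Their number $d$ satisfies $d\asymp K$. The intervals $J_j=[y_j/2,3y_j/2]$ are disjoint and do not meet $I_{h'}$. Put
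$$
c_j=\n(\rho>y_j/4)\asymp y_j^{-\beta},\qquad \mu_j=\ell c_j .
$$
Both $\mu_j$ and $1/(c_jh'^\beta)$ are at least $c\,\ee^{\beta K/3}$.

\step{Step 1.} We first condition so that the intervals $J_j$ become independent. Call an excursion from $y_j$ \emph{large} if it goes further than $y_j/4$ from $y_j$, and \emph{small} otherwise. A \emph{stay} at $y_j$ begins at the first visit to $y_j$, or at the end of a large excursion from $y_j$, and lasts until the next large excursion from $y_j$ begins. Stays at different points are disjoint in time, and a stay at $y_j$ changes only scores in $J_j$. The \emph{skeleton} is the sequence of pieces of path that remain when all stays are cut out.

Apply the strong Markov property at the start of each stay, and excursion theory at $y_j$. The local time at $y_j$ gained during the stay is exponential with rate $c_j$. The stay consists of an independent Poisson process of small excursions run for this amount of local time, and the path after the stay is independent of both. Hence $X$ can be constructed from the following independent objects: the skeleton; for each $j$, a Poisson process $\Pi_j$ of small excursions indexed by $(0,\infty)$; and standard exponential variables $\mathbf e_{j,1},\mathbf e_{j,2},\dots$. The successive stays at $y_j$ use successive pieces of $\Pi_j$, of lengths $\mathbf e_{j,i}/c_j$. Let $\G$ be generated by the skeleton and all the $\Pi_j$.

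The positions of $T$, $T'$ and $\tau(s)$ within the skeleton are $\G$-measurable. So are the number $N_j$ of stays at $y_j$ before $T$ and, on $\{T\leq T'\}$, the number $N_j'$ of stays between $T$ and $T'$. Given $\G$, and on $\{T\leq T'\}$, the variables
$$
\Gamma_j=c_jL^{y_j}_T,\qquad \Gamma_j'=c_j\left(L^{y_j}_{T'}-L^{y_j}_T\right)
$$
are all independent, with gamma laws of shapes $N_j$ and $N'_j$. The scores in $J_j$ at time $T$ are non-decreasing functions of $\Gamma_j$, and those at time $T'$ are non-decreasing functions of $\Gamma_j+\Gamma_j'$. All other scores at these times are $\G$-measurable. So there are $\G$-measurable events $D_0,D_0'$ and thresholds $a_j,a_j'$ such that, up to null sets,
$$
D=D_0\cap\bigcap_j\{\Gamma_j<a_j\},\qquad D'=D_0'\cap\bigcap_j\{\Gamma_j+\Gamma_j'<a_j'\}.
$$
Here $\{\Gamma_j<a_j\}$ is the event $\{\max_{J_j}\La_T<\ell\}$. Let $p_j$, $p_j'$ and $q_j$ be the conditional probabilities given $\G$ of $\{\Gamma_j<a_j\}$, of $\{\Gamma_j+\Gamma'_j<a'_j\}$ and of their intersection. Then
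\begin{equation}\label{product}
\p_z(D|\G)=\ind_{D_0}\prod_jp_j,\quad \p_z(D'|\G)=\ind_{D'_0}\prod_jp'_j,\quad \p_z(D\cap D'|\G)=\ind_{D_0\cap D_0'}\prod_jq_j .
\end{equation}

\step{Step 2.} We show that, for a large constant $B$, the following hold outside a negligible $\G$-measurable event:
\begin{itemize}
\item[(1)] $T\leq T'$ and $N_j'\geq\theta\mu_j/4$ for all $j$;
\item[(2)] $N_j\geq\mu_j-B\sqrt{\mu_j}$ for at least $3d/4$ indices $j$;
\item[(3)] $p_j\leq\p_z(\Gamma_j<\mu_j+3\sqrt{\mu_j}\mid\G)+\ee^{-K}$ for all $j$.
\end{itemize}
Let $\Delta=K\sqrt{\ell h'^\beta}$, so that $\Delta\leq\theta\ell/4$ and $c_j\Delta\leq\sqrt{\mu_j}$. By \eqref{modulus} with truncation level $3\ell$, outside a negligible event,
\begin{equation}\label{sandwich}
\tau(\ell-\Delta)\leq T\leq\tau(\ell+\Delta)\leq\tau(\ell+\theta\ell-\Delta)\leq T' .
\end{equation}
Let $\nu_j(e)$ be the number of stays at $y_j$ during an excursion $e$ from $0$. Given that $e$ hits $y_j$, this number is geometric, with mean $c_jR(y_j)\leq C$ by Wald's identity. Hence $\n(\nu_j)=c_j$ and $\n(\nu_j^4)\leq Cc_j$. For $i\leq j$, H\"older's inequality gives
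\begin{equation}\label{cov}
\n(\nu_i\nu_j)\leq Cc_i^{1/4}c_j^{3/4}\leq C\sqrt{c_ic_j}\;4^{-\beta(j-i)/4}.
\end{equation}
We also use the following bound, valid for every integrable $f\geq0$:
\begin{equation}\label{lowertail}
\E\Big[\exp\Big(s\,\n(f)-\sum_{v\leq s}f(e_v)\Big)\Big]\leq\exp\left(s\,\n(f^2)/2\right).
\end{equation}
Taking for $f$ a small multiple of $\nu_j$, we see that the number of stays at $y_j$ between the two middle inverse local times in \eqref{sandwich} is less than $\theta\mu_j/4$ with probability at most $\ee^{-c\theta\mu_j}$. This gives (1).

For a set $\mathcal J$ of indices take $f=\sum_{j\in\mathcal J}\nu_j/\sqrt{\mu_j}$ and $s=\ell-\Delta$. By \eqref{cov}, the right hand side of \eqref{lowertail} is at most $\ee^{Cd}$. A union bound over $\mathcal J$ shows that, together with \eqref{sandwich}, the failure of (2) has probability at most $2^d\ee^{Cd-(B-1)d/4}$. This is negligible for $B$ large.

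Finally, if $\mu_j+3\sqrt{\mu_j}\leq\Gamma_j<a_j$, then $L^{y_j}_T\geq\ell+3\sqrt{\ell/c_j}$ while $\La^{y_j}_T<\ell$. By \eqref{modulus} with $r=1$, this has probability at most $C\ee^{-c/c_j}$. Markov's inequality, applied to its conditional probability given $\G$, yields (3).

\step{Step 3.} Assume (1)--(3). Choose a constant $\varepsilon_0>0$ such that $\varepsilon_0^{d/4}\leq\ee^{-10K}$. If $p_j<\varepsilon_0$ for at least $d/4$ indices, then $\p_z(D|\G)\leq\ee^{-10K}$.

Otherwise at least $d/2$ indices satisfy both $p_j\geq\varepsilon_0$ and the inequality in (2). Fix such a $j$. By (2), (3) and the central limit theorem, $p_j\leq1-c$. By (3) and Chebyshev's inequality, $N_j\leq2\mu_j$. Since $p_j$ is bounded away from $0$ and $1$, we have $|a_j-N_j|\leq C\sqrt{\mu_j}$. So the conditional density of $\Gamma_j$ is at least $c/\sqrt{\mu_j}$ within distance $\sqrt{\mu_j}$ of $a_j$.

Put $g=\sqrt{\theta\mu_j}/4$, which is at most $\sqrt{N'_j}/2$ by (1). If $a'_j-a_j\leq N'_j$, then
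$$
p_j-q_j\geq\p_z\left(a_j-g<\Gamma_j<a_j,\ \Gamma'_j>N'_j+g\mid\G\right)\geq c\sqrt\theta .
$$
If $a'_j-a_j>N'_j$, then
$$
p'_j-q_j\geq\p_z\left(a_j<\Gamma_j<a_j+g,\ \Gamma'_j<N'_j-g\mid\G\right)\geq c\sqrt\theta .
$$
In both cases $q_j^2\leq(1-c\sqrt\theta)p_jp_j'$. For the remaining indices $q_j^2\leq p_jp'_j$. By \eqref{product},
$$
\p_z(D\cap D'|\G)\leq(1-c\sqrt\theta)^{d/4}\sqrt{\p_z(D|\G)\,\p_z(D'|\G)} .
$$
We bound the geometric mean by the arithmetic mean and take expectations.
\end{proof}

\section{Proof of Theorem \ref{T:return}}\label{S:return}

We begin with the upper bound. Put $S_0=t^{\beta/\alpha}$ and $K_0=\log(t^{1/\alpha}/h)$. We may assume that $K_0$ is large. Since $\alpha/\beta\geq2$, \eqref{maxtail} gives $\p(\La^*_t\leq S_0/K_0)\leq C\ee^{-cK_0^2}$. Outside this event, for every $u\geq t$ we have $\La^*_u\in[S,2S]$ for some $S=2^iS_0\geq S_0/(2K_0)$, $i\in\Z$. Apply Lemma \ref{L:upper} with
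$$
K=K_0+i\beta^{-1}\log2\geq K_0/2,\qquad k=2^{-i\alpha/\beta}.
$$
The probability in the theorem is thus at most
$$
CK_0^2\ee^{-K_0}\sum_{i\in\Z}(1+|i|)^2\,2^{-i/\beta}\exp\left(-c2^{-i\alpha/\beta}\right)+C\ee^{-4K_0}\leq CK_0^2\ee^{-K_0}.
$$

We prove the lower bound in a form that will also serve in the next section.

\begin{lemma}\label{L:lower}
Let $K$ be large and $1\leq b\leq K/2$. Let $h_u$, $u\in[U,U+b]$, be a non-decreasing function with $h_u\geq2$ and $\ee^{u-K-1}\leq h_u\leq\ee^{u-K}$. Put $D_u=D(\ee^{\beta u},h_u)$ and
$$
Y=\int_U^{U+b}\ind_{D_u}\ind_{\{\vartheta(\ee^{\beta u})>c_*\ee^{\alpha u}\}}\,\dd u .
$$
Then $\p(Y>0)\geq cbK^2\ee^{-K}$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $Y_0=\int_U^{U+b}\ind_{D_u}\dd u$. By Lemma \ref{L:first}, $\E[Y_0]\geq\E[Y]\geq cb\,\ee^{-K}$. For $u<u'$ we have $\log(\ee^u/h_{u'})\geq K/2$, and
\begin{equation}\label{kernel}
\int_0^{K}\exp\left(-cK\sqrt{v\wedge1}\right)\dd v\leq CK^{-2}.
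\end{equation}
Hence Lemma \ref{L:two} gives
$$
\E[Y_0^2]\leq CK^{-2}\E[Y_0]+Cb^2\ee^{-5K}\leq CK^{-2}\E[Y_0].
$$
Lemma \ref{L:upper}, applied with $k=0$ to at most $Cb$ dyadic values of $S$, gives $\p(Y_0>0)\leq CbK^2\ee^{-K}$. Since $\E[Y_0]^2\leq\p(Y_0>0)\E[Y_0^2]$, it follows that $\E[Y_0]\leq Cb\,\ee^{-K}$. Therefore $\E[Y^2]\leq\E[Y_0^2]\leq CbK^{-2}\ee^{-K}$, and we conclude by $\p(Y>0)\geq\E[Y]^2/\E[Y^2]$.
\end{proof}

For the lower bound in the theorem, monotonicity in $t$ allows us to assume that $t^{1/\alpha}/h$ is large. Define $U$ and $K$ by $c_*\ee^{\alpha U}=t$ and $\ee^{U-K}=h$, and apply Lemma \ref{L:lower} with $b=1$ and $h_u=h$. On $\{Y>0\}$ the favourite set is contained in $I_h$ at some time after $t$. Since $K$ and $\log(t^{1/\alpha}/h)$ differ by a constant, Theorem \ref{T:return} is proved.

\section{Proof of Theorem \ref{T:test}}\label{S:test}

Multiplying $\varphi$ by a constant does not affect the integral test. So it is enough to show that the lower limit is at least $1$ in the convergent case, and at most a constant independent of $\varphi$ in the divergent case.

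Suppose that the integral converges. Then $\varphi(t)\to0$, and by increasing $\varphi$ we may assume that $\varphi(t)\geq(\log t)^{-2}$. Apply Theorem \ref{T:return} with $t=2^n$ and $h=2^{(n+1)/\alpha}\varphi(2^n)$. For large $n$ the probability is at most $C\varphi(2^n)(\log n)^2$, which is summable. By the Borel--Cantelli lemma, $|V_t|>t^{1/\alpha}\varphi(t)$ for all large $t$.

\bigskip

Suppose now that the integral diverges. We may assume that for large $t$,
\begin{equation}\label{reduce}
(\log t)^{-2}\leq\varphi(t)\leq(\log t)^{-1/2}.
\end{equation}
To see this, first replace $\varphi$ by $\varphi\wedge(\log t)^{-1/2}$. The integral still diverges: either the function is eventually unchanged, or for arbitrarily large $t$ it is at least $(\log t)^{-1/2}$ on the whole of $[\sqrt t,t]$. Then take the maximum with $(\log t)^{-2}$. This is harmless, because $|V_t|\,t^{-1/\alpha}(\log t)^2\to\infty$ by the convergent case.

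Put $u_n=10n\log n$, $t_n=\ee^{\alpha u_n}$ and $K_n=\log(1/\varphi(t_n))$. By \eqref{reduce}, $\frac12\log n\leq K_n\leq3\log n$ for large $n$. Consider the process $X^{(n)}=X_{t_{n-1}+\,\cdot}-X_{t_{n-1}}$, with its own scores. Let $B_n$ be the event that
\begin{itemize}
\item for $X^{(n)}$, the variable $Y$ of Lemma \ref{L:lower} is positive, where $K=K_n$, $U=u_n-K_n$, $b=K_n/2$ and $h_u=\ee^{u-K_n}$; and
\item the maximal score of $X^{(n)}$ reaches $\ee^{\beta(u_n-K_n/2)}$ by time $t_n-t_{n-1}$.
\end{itemize}
Because of the second condition, $B_n$ depends only on the increments of $X$ over $[t_{n-1},t_n]$. So the events $B_n$ are independent. By Lemma \ref{L:lower} and \eqref{maxtail}, for large $n$,
$$
\p(B_n)\geq cK_n^3\ee^{-K_n}-C\exp\left(-c\,\ee^{\alpha K_n/2}\right)\geq c(\log n)^3\varphi(t_n)\geq c\int_{t_n}^{t_{n+1}}\varphi(t)(\log\log t)^2\,\frac{\dd t}t .
$$
Hence infinitely many $B_n$ occur almost surely. As $u_n-u_{n-1}-2K_n\geq4\log n$, Lemma \ref{L:prelim}(i) and the Borel--Cantelli lemma show that, almost surely, for all large $n$,
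\begin{equation}\label{past}
\sup_{t\leq t_{n-1}}|X_t|\leq\ee^{u_n-2K_n}.
\end{equation}

Suppose that $B_n$ and \eqref{past} hold. Then there are $u\geq u_n-K_n$ and a time $t\in(t_{n-1},t_n]$, with $t>c_*\ee^{\alpha u}$, such that all favourite levels of $X^{(n)}$ at time $t-t_{n-1}$ lie in $I_{h_u}$. In the original coordinates they lie in $I_{2h_u}$. By \eqref{past} and \eqref{local}, the path before $t_{n-1}$ adds score only inside $I_{2h_u}$. Therefore $F_t\subset I_{2h_u}$, and
$$
|V_t|\leq2\ee^u\varphi(t_n)\leq2c_*^{-1/\alpha}\,t^{1/\alpha}\varphi(t).
$$
This proves Theorem \ref{T:test}.

\section{Proof of Theorem \ref{T:count}}\label{S:count}

We first bound the mean from above. For $S\geq1$ let $W(S)$ be the number of $x\in\Z$ such that $X$ enters $x+I_{3/2}$ by time $\vartheta(3S)$. Since $\alpha>1$, Lemma \ref{L:prelim}(i) gives $\E[\sup_{u\leq t}|X_u|]\leq Ct^{1/\alpha}$ for $t\geq1$. Cutting time into blocks of length $S^{\alpha/\beta}$ and using \eqref{maxtail}, we find
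$$
\E[W(S)]\leq4+CS^{1/\beta}\sum_{j\geq0}\p\left(\vartheta(3S)\geq jS^{\alpha/\beta}\right)\leq CS^{1/\beta}.
$$
Let $N(S)$ be the number of $x\in\Z$ such that $x+I_1$ meets $F_u$ at some time $u$ with $\La^*_u\in[S,2S]$. Such an $x$ is counted by $W(S)$. Moreover, restart the process on its first entry into $x+I_{3/2}$, with its position then as origin. The scores in $x+I_1$ are unchanged and the others do not increase. So the restarted process satisfies the event of Lemma \ref{L:upper} with $h=3$ and $k=0$. By the strong Markov property, for all $S$ greater than a constant $S_1$,
$$
\E[N(S)]\leq\E[W(S)]\cdot C(\log S)^2S^{-1/\beta}\leq C(\log S)^2 .
$$
On $\{\La^*_t\leq t\}$ we have $\mathcal N_t\leq W(S_1)+\sum N(S)$, where the sum is over the powers of two in $[S_1,t]$. The event $\{\La^*_t>t\}$ has probability at most $C\exp(-ct^{1/\alpha})$ by \eqref{maxtail}. It contributes a bounded amount to $\E[\mathcal N_t]$, by $\mathcal N_t\leq2\sup_{u\leq t}|X_u|+4$ and H\"older's inequality with an exponent in $(1,\alpha)$. Hence $\E[\mathcal N_t]\leq C(\log t)^3$.

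\bigskip

For the lower bound we may assume that $t$ is large. Write $t=\ee^{3\alpha U}$. For integers $|x|\leq\ee^{4U}$ define
$$
Y_x=\int_U^{2U}\ind_{\{F_{\vartheta(\exp(\beta u))}\subset x+I_2\}}\,\dd u .
$$
Clearly $\sum_xY_x\leq5U$. Apply Lemma \ref{L:two} with $z=-x$ and $h=h'=2$, and use \eqref{kernel} with $K=U$. This gives
$$
\E\Big[\sum_xY_x^2\Big]\leq CU^{-2}\,\E\Big[\sum_xY_x\Big]+C\ee^{4U}U^2\ee^{-10U}\leq\frac CU .
$$
By Lemma \ref{L:prelim}, outside an event of probability at most $C\ee^{-\alpha U}=Ct^{-1/3}$, we have $\vartheta(\ee^{2\beta U})\leq t$ and $\sup_{u\leq t}|X_u|\leq\ee^{4U}-2$. Each set $F_{\vartheta(\ell)}$ has diameter at most one, so in that case $\sum_xY_x\geq U$. Also at most $5\mathcal N_t$ of the $Y_x$ are then non-zero. By the Cauchy--Schwarz inequality,
$$
U^2\leq5\,\mathcal N_t\sum_xY_x^2 .
$$
Markov's inequality now yields $\p(\mathcal N_t\leq\varepsilon(\log t)^3)\leq C\varepsilon+Ct^{-1/3}$. In particular $\E[\mathcal N_t]\geq c(\log t)^3$.

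The almost sure bounds follow from these estimates by Markov's inequality and the Borel--Cantelli lemma along $t=\exp(2^n)$, since $\mathcal N_t$ is non-decreasing. This proves Theorem \ref{T:count}.

\section{Proof of corollaries}\label{S:cor}

\subsection{Proof of Corollary \ref{C:walk}}
Here $\Psi(\lambda)=1-\E[\ee^{\mathrm i\lambda\xi_1}]\sim\lambda^2\E[\xi_1^2]/2$ as $\lambda\to0$. By irreducibility, $\operatorname{Re}\Psi>0$ on $[-\pi,\pi]\setminus\{0\}$. So \eqref{H} holds with $\alpha=2$. With the score (c), $F_t$ is the set of most visited sites of $(\xi_0,\dots,\xi_{\pi_t-1})$, and $\mathcal N_t=A(\pi_t-1)$ when $\pi_t\geq1$. The almost sure statements follow from Theorems \ref{T:test} and \ref{T:count}, because $\pi_t/t\to1$ and the test is unchanged when $\varphi(t)$ is replaced by $\varphi(2t)$ or $\varphi(t/2)$. For the mean, independence gives $\E[A(n)]\,\p(\pi_{2n}>n)\leq\E[\mathcal N_{2n}]$. Conversely, $A(n)\geq\mathcal N_{n/2}$ with probability tending to one, and we use the tail bound of Theorem \ref{T:count}.

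Some authors do not count the visit at time $0$. The result for that convention follows by applying the corollary to $(\xi_{k+1}-\xi_1)_{k\geq0}$.

\subsection{Proof of Corollary \ref{C:stable}}
Condition \eqref{H} holds with $\alpha'=\alpha$. By scaling, the number of intervals in question has the law of $\mathcal N_t$ with $t=\varepsilon^{-\alpha}$, which gives the order of the mean. The almost sure statement follows from the first two bounds of Theorem \ref{T:count} and the Borel--Cantelli lemma along $\varepsilon=\exp(-2^n)$, since the number is monotone in $\varepsilon$ up to a factor of two.

\section{Application to spectrally negative processes}\label{S:app}

Let $X$ be spectrally negative, with mean zero, finite variance and Gaussian coefficient $\sigma>0$. An example is a Cram\'er--Lundberg surplus process with fair premium and square integrable claims, perturbed by a Brownian motion. Then $\operatorname{Re}\Psi(\lambda)\geq\sigma^2\lambda^2/2$ and $|\Psi(\lambda)|\leq\lambda^2\E[X_1^2]/2$, so \eqref{H} holds with $\alpha=\alpha'=2$. The function $R$ of Section \ref{S:lemmas} is here $y\mapsto W^{(0)}(|y|)$, where $W^{(0)}$ is the scale function.

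Fix a width $d>0$. The payoff of a corridor option, as considered in \cite{LRZ}, is the time that $X$ spends in an interval $(a,a+d)$. Applying the theorems to $X/d$ with the score (a) describes the corridor of width $d$ that pays most in hindsight. For fixed $h\geq2d$, the probability that a corridor centred within $h$ of the initial value is the best one at some maturity beyond $t$ is of order $t^{-1/2}(\log t)^2$ as $t\to\infty$. Moreover, although the range of $X$ up to time $t$ is of order $\sqrt t$, the centres of the corridors that are best at some maturity up to $t$ meet only of order $(\log t)^3$ of the intervals $[kd,(k+1)d)$. The same conclusions hold for spectrally negative strictly stable processes of index $\alpha\in(1,2)$, with $t^{1/\alpha}$ in place of $\sqrt t$.

\end{document}
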